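\documentclass[11pt,a4paper,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate,1]{label=(\alph*)}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{miniremark}[theorem]{}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Sn}{\mathbf{S}^n}
\newcommand{\J}{\mathbf{J}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\LM}{\mathscr{L}}
\newcommand{\HM}{\mathscr{H}}
\newcommand{\W}{\mathscr{W}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\oball}[2]{\mathbf{U}(#1,#2)}
\newcommand{\cball}[2]{\mathbf{B}(#1,#2)}
\newcommand{\jac}[1]{|{\textstyle\bigwedge_n} #1|}
\DeclareMathOperator{\Div}{div}
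\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lip}{Lip}

\title{The critical integrability of the mean curvature in $H$-systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n\ge2$ and let $u\in W^{1,n}(U,\R^{n+1})$ solve $-\Div(|\D u|^{n-2}\D u)=(H\circ u)\,\J u$ weakly in the unit ball $U$ of $\R^n$. The function $H$ may be unbounded, and the distortion of $u$ is not restricted. We prove that $\int|H\circ u|^n|\J u|<\infty$ implies local H\"older continuity with every exponent below~$1$, and continuity up to the boundary if the trace is continuous. With an exponent $p>n$ in place of $n$, the derivative is locally H\"older continuous. The exponent $n$ is optimal: for each $n\ge2$ we construct a smooth $H$, growing more slowly than any power, and an unbounded weak solution with $\int|H\circ u|^p|\J u|<\infty$ for all $0<p<n$. The continuity theorem extends to a differential inequality with measurable coefficients in any codimension. Its proof uses optimal transport in the target. The example is an infinite tree of bubbles joined by long $n$-harmonic necks.
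\end{abstract}

\section{Introduction}

Fix an integer $n\ge2$, the open unit ball $U$ of $\R^n$, and a Borel function $H:\R^{n+1}\to\R$. This paper concerns weak solutions $u\in W^{1,n}(U,\R^{n+1})$ of the $H$-system
\[
 -\Div\bigl(|\D u|^{n-2}\D u\bigr)=(H\circ u)\,\J u\,;
\]
see~\ref{def:hsys}. Instead of bounding $H$, we measure its size on the image of $u$ by
\[
 \W_p=\int_U|H\circ u|^p\,|\J u|\qquad\text{for $0<p<\infty$}\,.
\]
For a conformal immersion this is a multiple of the integral of the $p$-th power of the modulus of the mean curvature. It is invariant under dilations of the target when $p=n$.

In the plane, continuity was obtained by Wente~\cite{Wen69} for constant $H$, by Gr\"uter~\cite{Gru81} for conformal solutions and bounded $H$, by Bethuel~\cite{Bet92} for bounded Lipschitz $H$, and by Rivi\`ere~\cite{Riv07} for all bounded $H$. M\"uller and Schikorra~\cite{MS09} extended the last result to the boundary.

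In higher dimensions, Mou and Yang~\cite{MY96} treated conformal solutions with bounded $H$. Fusco, Kristensen, Leone, and Verde~\cite{FKLV18} treated locally bounded solutions with bounded continuous $H$. Results under further assumptions on $H$ or on $u$ are surveyed by Schikorra and Strzelecki~\cite{SS17}, whose Problem~2.4 asks for continuity when $H$ is bounded and Lipschitz. For $n\ge3$, antisymmetry of the potential alone does not give continuity, by examples of Martino and Schikorra~\cite{MaSc26} and of Schlagenhauf~\cite{Sch26}.

The closest earlier work is that of Kolasi\'nski~\cite{Kol26}. He assumes that $H$ is bounded and continuous and that the distortion $|\D u|^n/|\J u|$ is bounded where $|u|$ is large. He obtains local H\"older continuity of $u$, and of $\D u$ if $H$ is locally Lipschitz. His method is to push forward $|\D u|^{n-2}\D u\circ\D u^*$ by $u$ and to apply the Michael--Simon type inequality of De~Philippis, Gennaioli, Pigati, and Rindler~\cite{DGPR26}.

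We determine the exact integrability of $H$ that forces continuity.

\begin{theorem}[cf.~\ref{cor:hsys}]\label{thm:A}
Let $u$ be a weak solution of the $H$-system.
\begin{enumerate}
\item If $\W_n<\infty$, then $u$ is locally H\"older continuous with every exponent $\alpha<1$. If also its trace is continuous, then $u$ is continuous on the closure of $U$.
\item If $\W_p<\infty$ for some $p>n$, then $\D u$ is locally H\"older continuous.
\end{enumerate}
\end{theorem}

\begin{theorem}[cf.~\ref{thm:example}]\label{thm:B}
For every $n\ge2$ there are $H\in C^\infty(\R^{n+1})$, with $H(y)=O(|y|^\varepsilon)$ as $|y|\to\infty$ for every $\varepsilon>0$, and a weak solution which is not locally bounded and has $\W_p<\infty$ for all $0<p<n$.
\end{theorem}

Thus finiteness of $\W_p$ implies continuity if and only if $p\ge n$. A bounded Borel function $H$ satisfies all hypotheses of~\ref{thm:A}. So the theorem of~\cite{Kol26} holds without the distortion bound and without continuity of $H$, and \cite[Problem~2.4]{SS17} has a positive answer. On the other hand, by~\ref{thm:B}, boundedness of $H$ cannot be replaced by a bound of power growth, even for $n=2$ and smooth~$H$.

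H\"older continuity uses neither the codimension, nor the direction of the right-hand side, nor any regularity of the coefficients.

\begin{theorem}[cf.~\ref{thm:holder}]\label{thm:C}
Let $N\ge n$, let $a:U\to\Hom(\R^n,\R^n)$ be bounded, measurable and uniformly elliptic, and let $b\in L^n(U)$. Every $u\in W^{1,n}(U,\R^N)$ with
\[
 \bigl|\Div(|\D u|^{n-2}\D u\circ a)\bigr|\le b\,|\D u|^{n-2}\jac{\D u}^{1/n}
\]
is locally H\"older continuous, and is continuous up to the boundary if its trace is continuous.
\end{theorem}

The power $1/n$ of the Jacobian is optimal too; see~\ref{rem:power}.

For the positive results we keep the push-forward idea of~\cite{Kol26}. We replace the inequality of~\cite{DGPR26} by a determinant inequality, proved by the optimal transport method of Serre~\cite{Ser18}; related inequalities on smooth submanifolds are in~\cite{BE22,WY23}. It requires no bound on the distortion. It shows that the modulus of the right-hand side has small norm in the dual of $W^{1,n}_0$ on small balls, so that the system may be tested with $u$ itself.

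In the example, small bubbles are joined by long necks of little energy, of the kind known from Parker's work on bubbling~\cite{Par96}. Conformal invariance imposes a balancing condition at each bubble. We meet it by attaching further, weaker necks, and the process never stops. Gluing along a balanced graph goes back to Kapouleas~\cite{Kap90}, and finite dimensional reductions for $H$-bubbles appear in~\cite{CM04}.

\section{Notation and the \texorpdfstring{$H$}{H}-system}

\begin{miniremark}\label{mr:notation}
This section collects notation and standard facts. Open and closed balls are $\oball xr$ and $\cball xr$, $n'=n/(n-1)$, and $\|\cdot\|_{p,V}$ is the norm of $L^p(V)$. Inner products are written with $\bullet$. For linear maps, $A\bullet B=\trace(A^*\circ B)$, $|A|^2=A\bullet A$, and $\|A\|$ is the operator norm. The letters $c$ and $C$ denote positive constants that may change from line to line.

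For $A\in\Hom(\R^n,\R^N)$ we put $\jac A=\det(A^*\circ A)^{1/2}\le|A|^n$. Its square is the sum of the squares of the $n\times n$ minors of $A$. If $N=n+1$, then $\J(A)$ is the vector product of the columns of $A$, so $|\J(A)|=\jac A$ and $A^*\J(A)=0$. We write
\[
 \J u=\J(\D u)\,,\qquad G(A)=|A|^{n-2}A\,,\qquad \Delta_nu=\Div G(\D u)\,.
\]
An equation $-\Div\Sigma=f$ with $\Sigma\in L^{n'}$ and $f\in L^1$ is meant in the sense of distributions. By approximation it may be tested with all members of $W^{1,n}_0\cap L^\infty$.
\end{miniremark}

\begin{definition}\label{def:hsys}
A map $u\in W^{1,n}(U,\R^{n+1})$ is a \emph{weak solution of the $H$-system} if $(H\circ u)\,\J u\in L^1(U)$ and $-\Delta_nu=(H\circ u)\,\J u$.
\end{definition}

\begin{miniremark}\label{mr:harmonic}
A $W^{1,n}$ map $v$ with $\Delta_nv=0$ is called \emph{$n$-harmonic}. We use the following facts.
\begin{enumerate}
\item\label{h:mono} We have
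\begin{gather*}
 (G(A+B)-G(A))\bullet B\ge c(|A|+|B|)^{n-2}|B|^2\,,\\
 |G(A+B)-G(A)|\le C(|A|+|B|)^{n-2}|B|\,.
\end{gather*}
Hence the Dirichlet problem for $-\Delta_nv=g$, with $g$ bounded, has a unique solution, and $n$-harmonic maps minimise $\int|\D v|^n$.
\item\label{h:hull} An $n$-harmonic map takes values in the closed convex hull of its boundary values, because the nearest point projection onto this set does not increase the energy.
\item\label{h:uhl} (Uhlenbeck~\cite{Uhl77}.) There is $\gamma=\gamma(n,N)\in(0,1)$ such that every $n$-harmonic $v:\oball xr\to\R^N$ satisfies
\[
 \sup_{\oball x{r/2}}|\D v|+r^\gamma[\D v]_{C^{0,\gamma}(\oball x{r/2})}\le Cr^{-1}\|\D v\|_{n,\oball xr}\,.
\]
Where $\D v\ne0$, Schauder theory makes $v$ smooth.
\item\label{h:ift} At a non-constant affine map $v_*$, the linearisation of $\Delta_n$ is a strongly elliptic system with constant coefficients. By the implicit function theorem, boundary data $C^{2,1/2}$ close to $v_*$ on the unit sphere have $n$-harmonic extensions in $C^{2,1/2}(\cball01)$, which depend on the data in a Lipschitz way.
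\end{enumerate}
\end{miniremark}

\begin{miniremark}\label{mr:area}
We also use the area formula for Sobolev maps~\cite{Haj93}. If $V\subseteq\R^n$ is open and $v\in W^{1,n}(V,\R^n)$, there is a null set $Z$ such that
\[
 \int_V\theta\,|\det\D v|=\int_{\R^n}\ \sum_{x\in v^{-1}\{y\}\setminus Z}\theta(x)\,\mathrm dy
\]
for all measurable $\theta\ge0$, the sum being a measurable function of $y$.
\end{miniremark}

\section{A determinant inequality for push-forwards}

\begin{miniremark}
Here we prove the estimate behind all the positive results. When $v$ is the identity, \ref{thm:det} is a consequence of Serre's inequality~\cite{Ser18}, and we follow his use of a convex potential. Testing with its gradient composed with $v$ amounts to pushing $\Sigma\circ\D v^*$ forward by $v$. Different preimages of a point contribute with the same sign, so multiplicity only helps.
\end{miniremark}

\begin{lemma}\label{lem:convex}
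Suppose $g:\R^n\to[0,\infty)$ is continuous with compact support and $\int g^n=\LM^n(U)$. There are smooth convex functions $\phi_j$ on $\R^n$, each with bounded Hessian, such that $|\grad\phi_j|\le1$ and $\liminf_j(\det\D^2\phi_j)^{1/n}\ge g$ everywhere.
\end{lemma}

\begin{proof}
By the theorems of Brenier and McCann~\cite[Theorems~2.12 and~4.8]{Vil03}, there is a convex $\phi:\R^n\to\R$ with $\Lip\phi\le1$ whose gradient pushes $g^n\LM^n$ to Lebesgue measure on $U$, and the density $S$ of the absolutely continuous part of $\D^2\phi$ satisfies $\det S=g^n$ almost everywhere on $\{g>0\}$. Let $\phi_j=\phi*\varrho_j$ for standard mollifiers $\varrho_j$. The singular part of $\D^2\phi$ is positive semidefinite, so $\D^2\phi_j\ge S*\varrho_j$. On positive semidefinite matrices $\det^{1/n}$ is monotone and concave. Hence $(\det\D^2\phi_j)^{1/n}\ge g*\varrho_j\to g$.
\end{proof}

\begin{theorem}\label{thm:det}
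Suppose $V\subseteq\R^n$ is bounded and open, $v\in W^{1,n}(V,\R^n)$, and $a:V\to\Hom(\R^n,\R^n)$ and $w:V\to[0,\infty)$ are measurable with $a\xi\bullet\xi\ge w|\xi|^2$ for $\xi\in\R^n$. Suppose $\Sigma=\D v\circ a\in L^{n'}$ and $-\Div\Sigma=f\in L^1$. Then
\[
 n\,\LM^n(U)^{1/n}\,\bigl\|\eta\,w\,|\det\D v|^{1/n}\bigr\|_{n',V}\le\int_V\eta|f|+\int_V|\Sigma|\,|\D\eta|
\]
whenever $0\le\eta\in W^{1,n}_0(V)\cap L^\infty$.
\end{theorem}

\begin{proof}
Denote the right-hand side by $R$ and put $d=|\det\D v|$. Let $g$ and $\phi_j$ be as in~\ref{lem:convex}, and test the equation with $\eta\,(\grad\phi_j)\circ v$. The map $S_j=\D v^*\circ\D^2\phi_j(v)\circ\D v$ is symmetric and positive semidefinite, and we obtain $\int\eta\,a\bullet S_j\le R$. Moreover
\[
 a\bullet S_j\ge w\trace S_j\ge n\,w\,d^{2/n}\bigl(\det\D^2\phi_j(v)\bigr)^{1/n}\,.
\]
Fatou's lemma gives $n\int\eta\,w\,d^{2/n}g(v)\le R$.

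Let $\theta=\eta\,w\,d^{2/n-1}$ where $d>0$ and $\theta=0$ elsewhere. With $Z$ as in~\ref{mr:area}, let $m(y)$ be the sum of $\theta$ over $v^{-1}\{y\}\setminus Z$. Then $n\int mg\le R$ for every admissible $g$. By duality, $n\LM^n(U)^{1/n}\|m\|_{n'}\le R$. Since $(\sum\theta)^{n'}\ge\sum\theta^{n'}$, another application of~\ref{mr:area} yields
\[
 \int m^{n'}\ge\int_V\theta^{n'}d=\int_V(\eta w)^{n'}d^{1/(n-1)}\,.\qedhere
\]
\end{proof}

\section{Regularity}

\begin{miniremark}\label{mr:standing}
We now derive \ref{thm:A} and~\ref{thm:C}. Up to and including~\ref{thm:gradient} we assume that $N\ge n$, $u\in W^{1,n}(U,\R^N)$, $0\le b\in L^n(U)$, and that $a:U\to\Hom(\R^n,\R^n)$ is measurable with $a\xi\bullet\xi\ge|\xi|^2$ and $\|a\|\le\Lambda$. We assume further that
\begin{equation}\label{eq:system}
 -\Div\bigl(G(\D u)\circ a\bigr)=f\,,\qquad|f|\le b\,W\,,\qquad\text{where } W=|\D u|^{n-2}\jac{\D u}^{1/n}\,.
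\end{equation}
Since $W\le|\D u|^{n-1}$, the function $f$ is summable.
\end{miniremark}

\begin{lemma}\label{lem:dual}
There is $\Gamma=\Gamma(n,N,\Lambda)$ with the following property. If $V\subseteq U$ is open, $\Gamma\|b\|_{n,V}\le1/2$, and $\psi\in W^{1,n}_0(V,\R^N)$, then
\[
 \int_V|f|\,|\psi|\le\Gamma\|b\|_{n,V}\int_V|\D u|^{n-1}|\D\psi|\,,
\]
and \eqref{eq:system} may be tested with $\psi$.
\end{lemma}

\begin{proof}
Let $\eta=\min\{|\psi|,j\}$. Apply~\ref{thm:det} to each choice $v$ of $n$ components of $u$, with coefficients $|\D u|^{n-2}a$ and $w=|\D u|^{n-2}$. Summing the results gives
\[
 \|\eta W\|_{n',V}\le C_1\int\eta|f|+C_1\Lambda\int|\D u|^{n-1}|\D\eta|
\]
with $C_1=C_1(n,N)$. On the other hand $\int\eta|f|\le\|b\|_{n,V}\|\eta W\|_{n',V}<\infty$. With $\Gamma=2C_1\Lambda$ the term containing $f$ can be absorbed, and $j\to\infty$ gives the inequality. The last assertion follows by truncating the components of $\psi$ and using dominated convergence.
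\end{proof}

\begin{theorem}\label{thm:holder}
There are $\alpha>0$ and $C$, depending only on $n$, $N$ and $\Lambda$, such that a representative of $u$ satisfies
\begin{equation}\label{eq:holder}
 |u(y)-u(z)|\le C(|y-z|/r)^\alpha\|\D u\|_{n,\oball xr}\qquad\text{for $y,z\in\oball x{r/2}$}
\end{equation}
whenever $\oball xr\subseteq U$ and $\Gamma\|b\|_{n,\oball xr}\le1/2$. If the trace of $u$ is continuous, then $u$ extends continuously to the closure of $U$.
\end{theorem}

\begin{proof}
Let $\oball y{2s}\subseteq\oball xr$, let $A=\oball y{2s}\setminus\oball ys$, and let $u_A$ be the mean of $u$ over $A$. Take a cut-off function $0\le\zeta\le1$ supported in $\oball y{2s}$, equal to $1$ on $\oball ys$, with $|\D\zeta|\le2/s$. Testing with $\zeta(u-u_A)$ and using~\ref{lem:dual}, we get
\[
 \int\zeta|\D u|^n\le\bigl(\Lambda+\tfrac12\bigr)\int|\D u|^{n-1}|\D\zeta|\,|u-u_A|+\tfrac12\int\zeta|\D u|^n\,.
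\]
The H\"older and Poincar\'e inequalities give $\int_{\oball ys}|\D u|^n\le C\int_A|\D u|^n$. Filling the hole, we find
\[
 \int_{\oball ys}|\D u|^n\le\frac C{C+1}\int_{\oball y{2s}}|\D u|^n\,.
\]
Iteration and Morrey's lemma~\cite[Chapter~III]{Gia83} prove~\eqref{eq:holder}. The smallness condition holds on all balls of sufficiently small radius.

Now let $x\in U$ be near the boundary, $r=1-|x|$, and $V=U\cap\oball{x/|x|}{2r}$. By~\eqref{eq:holder}, $u(x)$ differs from the mean of $u$ over $\oball x{r/2}$ by at most $C\|\D u\|_{n,V}$. By the Poincar\'e and trace inequalities on $V$, the same bound holds for the difference between this mean and the mean of the trace over $\partial U\cap\oball{x/|x|}{2r}$. Since $\|\D u\|_{n,V}\to0$ as $r\to0$, the last assertion follows.
\end{proof}

\begin{theorem}\label{thm:gradient}
If $a$ is the identity, then $u$ is locally H\"older continuous with every exponent $\alpha<1$. If moreover each compact $K\subseteq U$ admits $\delta>0$ and $C$ with $\|b\|_{n,\oball xr}^{1/(n-1)}\le Cr^\delta$ for $x\in K$ and small $r$, then $\D u$ is locally H\"older continuous.
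\end{theorem}

\begin{proof}
For $x$ in a compact subset of $U$ and small $r$, put $E(r)=\|\D u\|_{n,\oball xr}$ and $\varepsilon(r)=\|b\|_{n,\oball xr}^{1/(n-1)}$. Then $\varepsilon(r)\to0$ uniformly in $x$. Let $v$ be $n$-harmonic in $\oball xr$ with the boundary values of $u$. By~\ref{mr:harmonic}\ref{h:mono} and~\ref{lem:dual},
\[
 c\|\D u-\D v\|_n^n\le\int f\bullet(u-v)\le\Gamma\varepsilon(r)^{n-1}E(r)^{n-1}\|\D u-\D v\|_n\,.
\]
Thus $\|\D u-\D v\|_n\le C\varepsilon(r)E(r)$, while $\|\D v\|_n\le E(r)$. For $s\le r/2$, \ref{mr:harmonic}\ref{h:uhl} gives
\begin{gather*}
 E(s)\le C\bigl(s/r+\varepsilon(r)\bigr)E(r)\,,\\
 \|\D u-\D v(x)\|_{n,\oball xs}\le C\bigl((s/r)^{1+\gamma}+\varepsilon(r)\bigr)E(r)\,.
\end{gather*}
Given $\alpha<1$, choose $\theta\le1/2$ with $2C\theta\le\theta^\alpha$. Once $\varepsilon(r)\le\theta$, we have $E(\theta r)\le\theta^\alpha E(r)$. Hence $E(r)\le C_\alpha r^\alpha$, and Morrey's lemma applies.

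Under the additional hypothesis take $s=r^{1+\delta/(1+\gamma)}$. The second estimate is then bounded by $C_\alpha r^{\alpha+\delta}$. For $\alpha$ close to $1$ this equals $C_\alpha s^{1+\gamma'}$ with $\gamma'>0$. Campanato's criterion~\cite[Chapter~III]{Gia83} completes the proof.
\end{proof}

\begin{corollary}\label{cor:hsys}
Theorem~\ref{thm:A} holds.
\end{corollary}

\begin{proof}
Put $b=|H\circ u|\,|\J u|^{1/n}$. Since $|\J u|^{(n-2)/n}\le|\D u|^{n-2}$, we have $|(H\circ u)\,\J u|\le bW$, and $\int b^n=\W_n$. So (a) follows from~\ref{thm:holder} and~\ref{thm:gradient}. If $\W_p<\infty$ with $p>n$, H\"older's inequality gives $\W_n<\infty$ and
\[
 \int_{\oball xr}b^n\le\W_p^{n/p}\Bigl(\int_{\oball xr}|\D u|^n\Bigr)^{1-n/p}\,.
\]
By the proof of~\ref{thm:gradient}, the last factor decays like a power of $r$, locally uniformly in $x$. The second part of~\ref{thm:gradient} gives (b).
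\end{proof}

\begin{remark}\label{rem:power}
For $0\le\mu\le1$ consider the inequality $|\Delta_nu|\le C|\D u|^{n(1-\mu)}\jac{\D u}^\mu$. If $\mu\ge1/n$, it implies~\eqref{eq:system} with $b=C|\D u|$, so its solutions are continuous.

If $\mu<1/n$, choose $1/n<s<1$ with $(n-1)\mu\le1-s$. In the coordinates $t=\log(1/|x|)$, $\omega=x/|x|$, let $u=(t^{-1-s}\omega,t^{1-s})$ for large $t$. In the cylindrical metric,
\[
 |\D u|\approx t^{-s}\,,\qquad\jac{\D u}\approx t^{-ns-n+1}\,,\qquad|\Delta_nu|\le Ct^{-(n-1)s-1}\,.
\]
Hence $u$ has finite energy and satisfies the inequality, which is conformally invariant. Since a point has zero $n$-capacity, $u$ is a weak solution near the origin. It is unbounded.
\end{remark}

\section{Necks}

\begin{miniremark}\label{mr:conservation}
This section describes the $n$-harmonic map on a long cylinder that connects two nearly flat discs. On an oriented Riemannian $n$-manifold, the measures with densities $|\D u|^n$, $\Delta_nu$ and $\J u$ depend only on the conformal class of the metric. The map
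\[
 T(A)=G(A)^*\circ A-n^{-1}|A|^n\,\mathrm{id}
\]
is symmetric and trace free, and $\Div T(\D u)=\D u^*(\Delta_nu)$ for $u\in C^2$. Therefore
\begin{equation}\label{eq:conservation}
 \Div\bigl(T(\D u)Y\bigr)=\Delta_nu\bullet\D u(Y)\qquad\text{for conformal Killing fields $Y$}\,.
\end{equation}
An $n$-harmonic map is a minimiser, so inner variations show that it satisfies~\eqref{eq:conservation} weakly.

Let $B=\cball01\subseteq\R^n$, $S=\partial B$, $\sigma=\HM^{n-1}(S)$, and $\beta=1/(4n)$. Fix a smooth function $\vartheta$ on $B$ which vanishes for $|x|\le1/3$ and equals $1$ for $|x|\ge2/3$.
\end{miniremark}

\begin{definition}\label{def:neck}
Suppose $0<\tau<1$, $r_0,r_1\in[\tau^{1/2},1]$, and $v_0,v_1\in C^2(B,\R^{n+1})$ are $n$-harmonic with
\[
 r_j\le|\D v_j|\le nr_j\,,\qquad|\D^2v_j|\le r_j\,,\qquad v_1(0)-v_0(0)=Lz\,,\qquad L\ge3\,,\qquad|z|=1\,.
\]
Put $t_0=\log(r_0/\tau)$, $t_1=t_0+L/\tau$, and $\ell=t_1+\log(r_1/\tau)$. The \emph{neck of slope $\tau$} is the $n$-harmonic map $v$ on $[0,\ell]\times S$ with $v(0,\omega)=v_0(\omega)$ and $v(\ell,\omega)=v_1(\omega)$.

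Let $v^0$ and $v^1$ be $v$ written in the conformal coordinates $x=e^{-t}\omega$ and $x=e^{t-\ell}\omega$, respectively. On $B$ we define
\[
 \hat v_j=v_j+\vartheta\,(v^j-v_j)\,,\qquad g_j=-\Delta_n\hat v_j\,.
\]
Thus $g_j$ is supported in $\{1/3\le|x|\le2/3\}$.
\end{definition}

\begin{miniremark}
The neck pulls at the centre of each disc with a force close to $\pm\sigma\tau^{n-1}z$. Part~\ref{n:momentum} below expresses this through~\eqref{eq:conservation}. To prove it we compare $v$ with an explicit map and observe that the leading error is a null Lagrangian.
\end{miniremark}

\begin{lemma}\label{lem:neck}
If $\tau$ is smaller than a constant depending only on $n$, the following hold for $j\in\{0,1\}$.
\begin{enumerate}
\item\label{n:energy} $\int|\D v|^n\le C(r_0^n+r_1^n+L\tau^{n-1})$.
\item\label{n:source} $g_j$ is smooth and $|g_j|+|\D g_j|\le r_j^{n-1}\tau^\beta$.
\item\label{n:momentum} For every conformal Killing field $Y$ on $B$,
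\[
 \Bigl|\int_Bg_j\bullet\D\hat v_j(Y)-(-1)^j\sigma\tau^{n-1}z\bullet\D v_j(0)\bigl(Y(0)\bigr)\Bigr|\le r_j\tau^{n-1+\beta}\|Y\|_{C^1(B)}\,.
\]
\item\label{n:cont} For fixed $r_0$ and $r_1$, the maps $g_j$ and $\hat v_j$ in $C^1(\{1/4\le|x|\le3/4\})$ depend continuously on $(\tau,v_0,v_1)\in\R\times C^2\times C^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\lambda=\log(1/\tau)$, so that $t_0\le\lambda$ and $\ell-t_1\le\lambda$.

\emph{Step 1: comparison.} Let $V_0=v_0(e^{-t}\omega)-v_0(0)$ and $V_1=v_1(e^{t-\ell}\omega)-v_1(0)$. In the product metric, $|\D V_0|$ lies between $\tau e^{t_0-t}$ and $n\tau e^{t_0-t}$, and $|V_0|\le n\tau e^{t_0-t}$. The same holds for $V_1$ with $e^{t-t_1}$. Writing $[s]^c=\min\{\max\{s,0\},c\}$, define
\[
 \bar v=v_0(0)+\tau[t-t_0]^{t_1-t_0}z+[t_0+1-t]^1V_0+[t-t_1+1]^1V_1\,.
\]
This map has the boundary values of $v$, and its energy gives~\ref{n:energy}.

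The field $\bar G=G(\D V_0)+G(\D V_1)+\tau^{n-1}z\otimes\mathrm dt$ is divergence free. Let $R=G(\D\bar v)-\bar G$. Then $|R|\le C\tau^{n-1}$ everywhere. For $t_0+1\le t\le t_1-1$ we have the better bound $|R|\le C\tau^{n-1}(e^{t_0-t}+e^{t-t_1})$. Also $|\D\bar v|\ge\tau$ outside the two bands $t_0<t<t_0+1$ and $t_1-1<t<t_1$.

Put $\phi=v-\bar v$ and $q=(|\D\bar v|+|\D\phi|)^{n-2}|\D\phi|^2$. By~\ref{mr:harmonic}\ref{h:mono}, $c\int q\le\int|R|\,|\D\phi|$. Young's inequality bounds the last integrand by $cq/2+C\tau^{2-n}|R|^2$ outside the bands and by $cq/2+C\tau^n$ on them. Hence
\begin{equation}\label{eq:q}
 \int q\le C\lambda\tau^n\,.
\end{equation}

\emph{Step 2: the force.} The vector $F=\int_{\{t\}\times S}G(\D v)(\partial_t)$ does not depend on $t\in(0,\ell)$. For $t_0+1\le t\le t_1-1$, distinguishing whether $|\D\phi|\le\tau^{3/2}$ or not, we get
\[
 |G(\D v)(\partial_t)-\tau^{n-1}z|\le C(\tau+|\D\phi|)^{n-2}|\D\phi|\le C\bigl(\tau^{n-1/2}+\tau^{-3/2}q\bigr)\,.
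\]
This interval has length at least $1/\tau$. Averaging over it and using~\eqref{eq:q} yields
\begin{equation}\label{eq:force}
 |F-\sigma\tau^{n-1}z|\le C\lambda\tau^{n-1/2}\,.
\end{equation}

\emph{Step 3: the source.} By the symmetry $t\mapsto\ell-t$ we may take $j=0$. From now on we use the coordinate $x=e^{-t}\omega$, divide all maps by $r_0$, and put $\varepsilon=\tau/r_0\le\tau^{1/2}$. On $\{\varepsilon\le|x|\le1\}$ we then have $\phi=v-v_0$, $1\le|\D v_0|\le n$, $|\D^2v_0|\le1$, and
\begin{equation}\label{eq:q2}
 \int_{\{\varepsilon\le|x|\le1\}}(1+|\D\phi|)^{n-2}|\D\phi|^2\le C\lambda\varepsilon^n\,.
\end{equation}
By~\ref{mr:harmonic}\ref{h:uhl}, $\D\phi$ is bounded in $C^{0,\gamma}$ on $\{1/6\le|x|\le5/6\}$. So \eqref{eq:q2} gives $|\D\phi|\le1/2$ there for small $\tau$. Schauder theory now bounds all derivatives of $v$ and $v_0$ on $\{1/5\le|x|\le4/5\}$.

On this set $\phi$ solves a linear, uniformly elliptic system in divergence form with coefficients $\int_0^1\D G(\D v_0+s\D\phi)\,\mathrm ds$. As $\phi=0$ on $S$, interior estimates, Poincar\'e's inequality and~\eqref{eq:q2} give
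\[
 \|\phi\|_{C^3(\{1/4\le|x|\le3/4\})}\le C\lambda^{1/2}\varepsilon^{n/2}\le C\lambda^{1/2}\tau^{1/2}\,.
\]
Since $g_0=\Delta_nv_0-\Delta_n(v_0+\vartheta\phi)$, this proves~\ref{n:source}.

If the data converge, rescale the $t$ intervals to a fixed one. The necks then converge in $W^{1,n}$, by minimality and uniform convexity. The interior bounds just obtained turn this into~\ref{n:cont}.

\emph{Step 4: the conservation law.} Assume $\|Y\|_{C^1}=1$ and let $s=\varepsilon^{1-1/n}$. Take a smooth radial $\zeta$ equal to $1$ for $|x|\le s$ and to $0$ for $|x|\ge2s$, with $|\D\zeta|\le2/s$. By~\eqref{eq:conservation} and $\Delta_nv=0$,
\[
 \int_Bg_0\bullet\D\hat v_0(Y)=\int T(\D v)Y\bullet\grad\zeta\,,\qquad F=\int G(\D v)(\grad\zeta)\,,
\]
where $F$ is now the force of the normalised map. Both right-hand sides vanish if $v$ is replaced by $v_0$. Put $A=\D v_0(0)$, $y=Y(0)$, and $\Phi(x,P)=T(P)Y(x)-G(P)^*Ay$. Then
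\begin{equation}\label{eq:Phi}
 \int_Bg_0\bullet\D\hat v_0(Y)-F\bullet Ay=\int\bigl(\Phi(x,\D v)-\Phi(x,\D v_0)\bigr)\bullet\grad\zeta\,.
\end{equation}
The derivative of $\Phi(0,\cdot)$ at $A$ maps $P$ to $G(A)^*Py-(G(A)\bullet P)y$. With $X=G(A)^*\phi$, Taylor's formula therefore gives, on $\spt\D\zeta$,
\[
 \Phi(x,\D v)-\Phi(x,\D v_0)=\D X(y)-(\Div X)y+O\bigl(s|\D\phi|+(1+|\D\phi|)^{n-2}|\D\phi|^2\bigr)\,.
\]
Integration by parts shows $\int(\D X(y)-(\Div X)y)\bullet\grad\zeta=0$. By~\eqref{eq:q2} and the Cauchy--Schwarz inequality, the modulus of~\eqref{eq:Phi} is at most
\[
 C\lambda\bigl(s^{n/2}\varepsilon^{n/2}+s^{-1}\varepsilon^n\bigr)\le C\lambda\varepsilon^{n-1+1/n}\le C\lambda\varepsilon^{n-1}\tau^{2\beta}\,.
\]
Undoing the normalisation and using~\eqref{eq:force}, we obtain~\ref{n:momentum}.
\end{proof}

\section{An unbounded solution}

\begin{miniremark}\label{mr:bubble}
The aim of this section is to prove~\ref{thm:B}. We begin with the model bubble. Write $y=(y',y_{n+1})$ for $y\in\R^{n+1}$. Let $M$ be the smooth boundary of a convex body, invariant under rotations about the last axis, such that
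\[
 M\cap\{|y'|\le R+2\}=\cball0{R+2}\times\{0,h\}
\]
for some $R,h>0$. We call these two discs the lower and the upper face. Let $\iota$ be the inclusion of $M$ and $\nu$ the outer normal, and orient $M$ so that $\J\iota=\nu$.

Solving an ordinary differential equation along the meridian gives a conformal diffeomorphism of $M$ onto the sphere $\Sn$. On each face it is a M\"obius map in the coordinate $y'$. Hence the space $\g$ of conformal Killing fields on $M$ has finite dimension $d$, and no non-zero member of $\g$ vanishes on a non-empty open set. We regard tangent fields as maps into $\R^{n+1}$.

Let $m=3d$. There are distinct points $x_1,\dots,x_m$ of the upper face with $|x_i'|<R$, and distinct vectors $\xi_1,\dots,\xi_m\in\R^n\times\{0\}$, such that the functionals $l_i(Y)=\xi_i\bullet Y(x_i)$ satisfy
\begin{equation}\label{eq:l}
 \operatorname{span}\{l_1,\dots,l_m\}=\g^*\,,\qquad l_1+\dots+l_m=0\,.
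\end{equation}
Indeed, in each of three disjoint open sets we can choose inductively $d$ distinct points, and vectors at them, whose functionals form a basis of $\g^*$. Keep the points, and consider the linear space of all $(\xi_i)$ with $\sum l_i=0$. In this space the vectors of any two of the three groups can be prescribed freely. So its generic element has the remaining properties.

After dilating $M$ we may assume that $|x_i'|\le R-3$ and that the closed unit discs $D_i\subseteq M$ centred at the $x_i$ are disjoint. Let $D_0$ be the closed unit disc about $x_0=0$ in the lower face. Each $D_i$ is identified with $B$ by translation. From now on constants may depend on these choices.
\end{miniremark}

\begin{lemma}\label{lem:bubble}
There are $H_*\in C_c^\infty(\R^{n+1})$, vanishing on $\{|y'|\le R\}$, and a continuous map $g\mapsto u^g$ from a neighbourhood of $0$ in $C^{0,1/2}(M,\R^{n+1})$ into $C^{2,1/2}(M,\R^{n+1})$, such that:
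\begin{enumerate}
\item\label{b:close} $\|u^g-\iota\|_{C^{2,1/2}}\le C\|g\|_{C^{0,1/2}}$, and $-\Delta_nu^g=g$ on $D_0\cup\dots\cup D_m$.
\item\label{b:balance} If $\int_Mg\bullet\D u^g(Y)=0$ for all $Y\in\g$, then $-\Delta_nu^g=H_*(u^g)\,\J u^g+g$ on $M$.
\end{enumerate}
\end{lemma}

\begin{proof}
The field $\Delta_n\iota$ is normal and vanishes on the faces. Choose $H_0\in C_c^\infty(\R^{n+1})$, vanishing on $\{|y'|\le R+3/2\}$, with $-\Delta_n\iota=H_0\nu$ on $M$. Let $\chi\ge0$ be smooth, supported in a tubular neighbourhood of $M$, zero on $\{|y'|\le R\}$, and positive on $M\cap\{|y'|\ge R+1\}$. Let $\delta$ be the signed distance to $M$, positive outside. For $K\ge0$ put
\[
 H_K=H_0-K\chi\delta\,,\qquad\mathscr E_K(u)=-\Delta_nu-H_K(u)\,\J u\,.
\]
Then $\mathscr E_K(\iota)=0$. The linearisation at $\iota$ is the strongly elliptic operator
\[
 \mathscr A_Kv=\mathscr A_0v+K\chi\,(v\bullet\nu)\nu\,,
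\]
which has index $0$. Its kernel contains $\g$, by conformal invariance.

Let $\mathscr Sv$ be the trace free symmetric part of $\D\iota^*\circ\D v$. Linearising the identity $\D u^*\mathscr E_K(u)=-\Div T(\D u)$ gives
\begin{equation}\label{eq:tangent}
 \int_M\mathscr A_Kv\bullet Y=2n^{n/2-1}\int_M\mathscr Sv\bullet\mathscr SY\qquad\text{for tangent fields $Y$}\,.
\end{equation}
In particular the range of $\mathscr A_K$ lies in the $L^2$ orthogonal complement $\g^\perp$.

We claim that $\ker\mathscr A_K=\g$ for some $K$. Otherwise there are $v_K\in\ker\mathscr A_K\cap\g^\perp$ with $\|v_K\|_2=1$, for $K=1,2,\dots$. The form $Q(v)=\int\mathscr A_0v\bullet v$ extends to $W^{1,2}$, is weakly lower semicontinuous there, and satisfies $Q(v)\ge c\|\D v\|_2^2-C\|v\|_2^2$. Since $Q(v_K)+K\int\chi(v_K\bullet\nu)^2=0$, a subsequence converges weakly in $W^{1,2}$ to some $v\in\g^\perp$ with
\[
 \|v\|_2=1\,,\qquad Q(v)\le0\,,\qquad\chi\,v\bullet\nu=0\,.
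\]
Thus $v=Y+\psi e_{n+1}$, with $Y$ tangent and $\psi$ supported in $\{|y'|\le R+1\}$. Suppose first that $Y$ and $\psi$ are smooth and $\spt\psi\subseteq\{|y'|<R+3/2\}$. Then $\mathscr Sv=\mathscr SY$, and $e_{n+1}\bullet\mathscr A_0v=-n^{n/2-1}\Delta\psi$ near $\spt\psi$. With~\eqref{eq:tangent} this gives
\[
 Q(v)=n^{n/2-1}\int_M\bigl(2|\mathscr SY|^2+|\D\psi|^2\bigr)\,.
\]
By approximation the formula holds for our limit $v$. Hence $\psi=0$ and $\mathscr SY=0$. The operator $\mathscr S$ has injective symbol on tangent fields, so $Y$ is smooth and $v\in\g$. This contradiction proves the claim.

Fix such a $K$ and let $H_*=H_K$. The range of $\mathscr A_K$ is then $\g^\perp$. Since $\int\chi|Z|^2>0$ for $0\ne Z\in\g$, the map $(v,Z)\mapsto\mathscr A_Kv-\chi Z$ is an isomorphism of $(C^{2,1/2}\cap\g^\perp)\times\g$ onto $C^{0,1/2}$. The inverse function theorem provides $u^g$ near $\iota$ and $Z\in\g$ with
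\[
 \mathscr E_K(u^g)=g+\chi\,\D u^g(Z)\,.
\]
For small $g$, both $\chi$ and $H_*(u^g)$ vanish on the discs, which proves~\ref{b:close}. Multiply the equation by $\D u^g(Z)$ and integrate. By~\eqref{eq:conservation} the left-hand side contributes nothing. Under the hypothesis of~\ref{b:balance} we get $\int\chi|\D u^g(Z)|^2=0$, hence $Z=0$.
\end{proof}

\begin{miniremark}\label{mr:tree}
We now place copies of $M$ in space. For a large integer $\kappa$ and $k\ge0$ put
\[
 \rho_k=\exp\bigl(-(k+\kappa)^2\bigr)\,,\qquad\tau_k=\exp\Bigl(-\bigl(1+\tfrac\beta{2n}\bigr)^{k+\kappa}\Bigr)\,,\qquad L_k=\tau_k^{-1/2}\,.
\]
As $\kappa\to\infty$, the quantities $\rho_k$, $\rho_{k+1}/\rho_k$, and $\tau_k^\varepsilon/\rho_{k+1}$ for any fixed $\varepsilon>0$ tend to $0$ uniformly in $k$. Moreover
\begin{equation}\label{eq:tau}
 \tau_{k+1}^{n-1}\ge\tau_k^{n-1+\beta/2}\,.
\end{equation}
Below, $\kappa$ is taken sufficiently large, and constants do not depend on $\kappa$ or $k$.

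The letter $w$ denotes a finite word in $1,\dots,m$, and $k=|w|$ is its length. We define similarities $P_w(y)=y_w+\rho_kO_wy$ with $O_w\in\mathbf{SO}(n+1)$, starting from $y_\varnothing=0$ and $O_\varnothing=\mathrm{id}$. Given $P_w$, let
\[
 z_{wi}=O_w\bigl(\rho_k\xi_i+(1-\rho_k^2|\xi_i|^2)^{1/2}e_{n+1}\bigr)\,,\qquad y_{wi}=P_w(x_i)+L_{k+1}z_{wi}\,,
\]
and let $O_{wi}$ be any rotation with $O_{wi}e_{n+1}=z_{wi}$. Let $K_{wi}$ be the convex hull of $P_w[\cball{x_i}2]\cup P_{wi}[\cball02]$. Finally put
\[
 H_w=\rho_k^{-1}H_*\circ P_w^{-1}\,,\qquad H=\sum_wH_w\,.
\]
\end{miniremark}

\begin{lemma}\label{lem:separation}
The function $H$ is smooth and $H(y)=O(|y|^\varepsilon)$ for every $\varepsilon>0$. It equals $H_w$ on $\oball{y_w}1$, and it vanishes on each $K_{wi}$. Moreover $|y_w|\ge L_k/4$ for $k\ge1$.
\end{lemma}

\begin{proof}
Call the segment from $y_w$ to $y_{wi}$ the edge $wi$. Its length is $L_{k+1}+O(\rho_k)$, and its direction differs from $z_{wi}$ by at most $\rho_{k+1}$. Also
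\[
 |z_{wi}-O_we_{n+1}|\le C\rho_k\,,\qquad|z_{wi}-z_{wj}|\ge c\rho_k\quad\text{for $i\ne j$}\,.
\]
This has two consequences. First, all edges have directions within $1/2$ of $e_{n+1}$, so the last coordinate increases by at least $L_{k+1}/4$ along the edge $wi$. Second, all edges whose label begins with $wi$ lie in a convex cone with vertex $y_w$, axis $z_{wi}$, and opening $C\rho_{k+1}$. For different $i$ these cones are separated by an angle $c\rho_k$, and $\rho_kL_{k+1}$ is large.

It follows that each vertex has distance greater than $2$ from each edge of which it is not an endpoint. Use the first fact if the vertex and the edge lie on a common path from the root. Otherwise use the second at their last common ancestor.

Choose $R_1$ such that $\cball0{R_1}$ contains $\spt H_*$ and the $2$-neighbourhood of $M$. We may assume $\rho_0R_1<1$. Then $\spt H_w\subseteq\oball{y_w}1$, and these balls are disjoint and locally finite. On $\spt H_w$ we have $|H|\le C/\rho_k$, and $|y|\ge L_k/4-1$ if $k\ge1$. This gives the growth bound.

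The set $K_{wi}$ lies within distance $1$ of the edge $wi$, so only $H_w$ and $H_{wi}$ could be non-zero on it. Each point of $P_w^{-1}[K_{wi}]$ is within distance $2$ of the ray from $x_i$ in the direction $O_w^{-1}z_{wi}=e_{n+1}+O(\rho_k)$. Each point of $P_{wi}^{-1}[K_{wi}]$ is within distance $2+2s\rho_k/L_{k+1}$ of $-se_{n+1}$ for some $s\ge0$. In both cases the points lying in $\cball0{R_1}$ satisfy $|y'|\le R$, so $H_*$ vanishes at them.
\end{proof}

\begin{miniremark}\label{mr:unknowns}
We shall join the disc $D_i$ of the bubble $w$ to the disc $D_0$ of the bubble $wi$ by a neck. The incoming neck is almost perpendicular to its face, so it hardly affects the condition in~\ref{lem:bubble}\ref{b:balance}. The outgoing necks are tilted, and by~\eqref{eq:l} their slopes can be tuned to meet that condition.

The unknowns are a number $c_w\in[1/2,3/2]$ for each non-empty word, and a map $g_w:M\to\R^{n+1}$ for each word. The map $g_w$ is required to be supported in $D_0\cup\dots\cup D_m$ and to satisfy $|g_w|\le2\tau_k^\beta$ and $\Lip g_w\le2\tau_k^\beta$. With the $C^{0,1/2}$ topology on each $g_w$ and the product topology, these families form a compact convex subset $\mathscr K$ of a locally convex space.

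Given an element of $\mathscr K$, let $u_w=P_w\circ u^{g_w}$. Let $v_{w,i}$ be the $n$-harmonic map on $D_i$ with the boundary values of $u_w$. By~\ref{lem:bubble}\ref{b:close} and~\ref{mr:harmonic}\ref{h:ift},
\begin{equation}\label{eq:close}
 \|P_w^{-1}\circ v_{w,i}-\iota\|_{C^2(D_i)}\le C\tau_k^\beta\,.
\end{equation}
The \emph{neck $wi$} is the one defined in~\ref{def:neck} by
\[
 (v_0,v_1)=(v_{w,i},v_{wi,0})\,,\qquad(r_0,r_1)=(\rho_k,\rho_{k+1})\,,\qquad\tau^{n-1}=c_{wi}\tau_{k+1}^{n-1}\,.
\]
By~\eqref{eq:close}, these data are admissible and satisfy
\begin{equation}\label{eq:direction}
 |L-L_{k+1}|\le1\,,\qquad|z-z_{wi}|\le2\tau_{k+1}^{1/2}\,.
\end{equation}
We denote the resulting maps $\hat v_0$ and $\hat v_1$ by $\hat v_{w,i}$ and $\hat v_{wi,0}$. Let $I_w=\{0,\dots,m\}$ for $w\ne\varnothing$, and $I_\varnothing=\{1,\dots,m\}$.
\end{miniremark}

\begin{lemma}\label{lem:fixed}
There is an element of $\mathscr K$ such that, for every word $w$, we have $u_w=\hat v_{w,i}$ on $D_i$ for $i\in I_w$, and $-\Delta_nu_w=H(u_w)\,\J u_w$ on $M\setminus\bigcup_{i\in I_w}D_i$.
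\end{lemma}

\begin{proof}
Let $\tilde g_w=-\rho_k^{1-n}O_w^{-1}\Delta_n\hat v_{w,i}$ on $D_i$ for $i\in I_w$, and $\tilde g_w=0$ elsewhere. By~\ref{lem:neck}\ref{n:source}, $\tilde g_w$ obeys the bounds imposed on $g_w$. Define $\mu_w\in\g^*$ by
\[
 \mu_w(Y)=-\sum_{i\in I_w}\int_{D_i}\Delta_n\hat v_{w,i}\bullet\D\hat v_{w,i}(Y)\,.
\]
Fix a norm on $\g$ and let $Y$ have norm $1$. We use~\ref{lem:neck}\ref{n:momentum}, \eqref{eq:close} and~\eqref{eq:direction}. For $i\ge1$ we have $O_w^{-1}z_{wi}\bullet Y(x_i)=\rho_kl_i(Y)$, so the $i$-th term of $\mu_w(Y)$ equals
\[
 \sigma\rho_k\tau_{k+1}^{n-1}\bigl(c_{wi}\rho_kl_i(Y)+O(\tau_k^\beta)\bigr)\,.
\]
Since $e_{n+1}\bullet Y(x_0)=0$, the term with $i=0$ is $O(\rho_k\tau_k^{n-1+\beta})$. By~\eqref{eq:tau} we conclude that
\[
 \mu_w=\sigma\rho_k^2\tau_{k+1}^{n-1}\Bigl(\sum_{i=1}^mc_{wi}l_i+\epsilon_w\Bigr)\,,\qquad\text{where }\|\epsilon_w\|\le C\tau_k^{\beta/2}/\rho_k\,.
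\]
Let $\Theta:\g^*\to\R^m$ be a linear right inverse of $(c_i)\mapsto\sum c_il_i$, and put $\tilde c_{wi}=1-\Theta(\epsilon_w)_i$. For large $\kappa$ these numbers lie in $[1/2,3/2]$.

Thus $(c,g)\mapsto(\tilde c,\tilde g)$ maps $\mathscr K$ into itself. By~\ref{lem:bubble}, \ref{mr:harmonic}\ref{h:ift} and~\ref{lem:neck}\ref{n:cont}, each of its coordinates is a continuous function of finitely many coordinates. The Schauder--Tychonoff theorem gives a fixed point.

At this point $\sum_ic_{wi}l_i=-\epsilon_w$ by~\eqref{eq:l}, so $\mu_w=0$. By~\ref{lem:bubble}\ref{b:close}, the maps $u_w$ and $\hat v_{w,i}$ solve the same Dirichlet problem on $D_i$, so they coincide there. Consequently
\[
 \rho_k^n\int_Mg_w\bullet\D u^{g_w}(Y)=\mu_w(Y)=0\qquad\text{for $Y\in\g$}\,.
\]
Now~\ref{lem:bubble}\ref{b:balance} and scaling give the equation with $H_w$ in place of $H$. Since $u_w[M]\subseteq\oball{y_w}1$, \ref{lem:separation} completes the proof.
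\end{proof}

\begin{theorem}\label{thm:example}
With $H$ as in~\ref{mr:tree}, the $H$-system has a weak solution in $U$ which is essentially unbounded on $\cball0{1/2}$ and has $\W_p<\infty$ for all $0<p<n$.
\end{theorem}

\begin{proof}
Take the element of $\mathscr K$ given by~\ref{lem:fixed}, and let $M_w=M\setminus\bigcup_{i\in I_w}D_i$. We first arrange the pieces in $\Sn$ by means of orientation preserving conformal diffeomorphisms $\Phi_w:M\to\Sn$, each of which is a M\"obius map on the faces.

Choose $\Phi_\varnothing$ as in~\ref{mr:bubble}. Given $\Phi_w$, let $\Psi:\R^n\cup\{\infty\}\to\Sn$ be the M\"obius map that agrees with $\Phi_w$ on $D_i\cong B$. Let $\ell$ be the length of the cylinder of the neck $wi$. Define $\Phi_{wi}$ by requiring
\[
 \Phi_{wi}(x)=\Psi\bigl(e^{-\ell}x/|x|^2\bigr)\qquad\text{for $x\in D_0\cong B$}\,.
\]
It preserves orientation, because the inversion reverses it and the two faces are oppositely oriented in the coordinate $y'$. The closure $B_{wi}$ of $\Phi_{wi}[M\setminus D_0]$ is the ball $\Phi_w[\cball0{e^{-\ell}}]$ inside $\Phi_w[D_i]$. The annulus $\Phi_w[D_i]\setminus B_{wi}$ is conformally the cylinder of the neck $wi$, with the two coordinates of~\ref{def:neck}.

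Let $E=\bigcap_{k\ge1}\bigcup_{|w|=k}B_w$, a compact set. Define $u$ on $\Sn\setminus E$ as $u_w\circ\Phi_w^{-1}$ on $\Phi_w[M_w]$ and as the neck map on each closed annulus. By~\ref{lem:fixed}, $u_w$ agrees with the adjacent neck where $2/3\le|x|\le1$, so $u$ is of class $C^1$. By~\ref{mr:harmonic}\ref{h:hull}, the neck $wi$ takes values in $K_{wi}$, where $H=0$. Hence $u$ solves the $H$-system weakly on $\Sn\setminus E$. From~\ref{lem:neck}\ref{n:energy} and scaling we get
\begin{gather*}
 \int_{\Sn\setminus E}|\D u|^n\le C\sum_km^k\bigl(\rho_k^n+\tau_k^{n-3/2}\bigr)<\infty\,,\\
 \int_{\Sn\setminus E}|H\circ u|^p|\J u|\le C_p\sum_km^k\rho_k^{n-p}<\infty\qquad\text{for $0<p<n$}\,.
\end{gather*}

It remains to remove $E$. Let $\zeta_k$ equal $0$ on the balls $B_w$ with $|w|=k$, $1-t/\ell$ on the necks $w$ with $|w|=k$, and $1$ elsewhere. Then $\zeta_k$ is Lipschitz, vanishes near $E$, tends to $1$ off $E$, and
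\[
 \int|\D\zeta_k|^n\le Cm^k\tau_k^{n-1}\to0\,.
\]
Since $\zeta_k=1$ on $\Phi_\varnothing[M_\varnothing]$, Poincar\'e's inequality shows that $E$ is a null set. Multiplying a truncation of $u$ by $\zeta_k$ and letting $k\to\infty$, we see that it belongs to $W^{1,n}(\Sn)$, with derivative bounded by $|\D u|$. As $u$ is bounded on $\Phi_\varnothing[M_\varnothing]$, Poincar\'e's inequality gives $u\in W^{1,n}(\Sn)$. Now test the system with $\zeta_k\psi$, where $\psi$ is smooth, and let $k\to\infty$. Since $(H\circ u)\,\J u$ is summable, the system holds on all of $\Sn$.

On the open set $\Phi_w[M_w]$ we have $|u|\ge L_k/4-1$ for $k\ge1$, and $L_k\to\infty$. An orientation preserving stereographic projection from $\Phi_\varnothing(x_0)$, followed by a dilation, carries all these sets into $\cball0{1/2}$. The restriction of the transplanted map to $U$ is the required solution.
\end{proof}

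\begin{remark}
The integrability threshold is thus settled, but the corresponding question about pointwise growth is not. The function constructed above satisfies $|H(y)|\le\exp\bigl(C(\log\log|y|)^2\bigr)$ for large $|y|$. We do not know the slowest growth of $H$ that permits an unbounded weak solution.
\end{remark}

\subsection*{Tool and computational resource disclosure}

This text was written by an AI model. No numerical or symbolic computation enters the proofs.

\end{document}
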